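# Specific heat of the planar Ising model with strongly dependent random couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ferromagnetic Ising model on the square lattice is studied when its couplings are a monotone function of a Gaussian field with correlations of order $|x|^{-a}$. For every $a\in(0,2)$ and every strength of the disorder, the quenched specific heat is proved to be finite and Hölder continuous at all temperatures. Thus Onsager's logarithmic singularity disappears in the whole range where Weinrib and Halperin predicted such disorder to be relevant. Bounds on energy correlations and on higher derivatives of the free energy are also obtained.

## 1. Introduction

Defects in real materials are seldom independent. Dislocations and grain boundaries, for example, produce correlations which decay as a power of the distance. Whether such disorder changes a phase transition is a classical question of statistical physics. The heuristic answer for independent impurities is due to Harris [20]. Weinrib and Halperin [31] extended it to correlations of order $|x|^{-a}$, where $a$ is less than the dimension. They predicted that the disorder is relevant if the correlation length exponent $\nu$ of the pure system satisfies $a\nu<2$, and that $\nu$ is then replaced by $2/a$.

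The planar Ising model is the basic test of this prediction. Without disorder, $\nu=1$ and the specific heat diverges logarithmically [27]. For independent couplings it is still expected to diverge, as an iterated logarithm [13]. For $0<a<2$, however, the predicted specific heat exponent is $\alpha=2-4/a<0$, so the specific heat should stay finite. Renormalization group computations for this model can be found in [10, 14, 29], and simulations in [6, 9].

Rigorous results are scarcer. For independent disorder, the paper [7] bounds a finite-size correlation length exponent from below. The papers [4, 12] show that in the plane such disorder makes the free energy once differentiable, but they do not control its second derivative. Crossing estimates and interface limits for weak independent bond disorder were recently obtained in [24, 28]. Smoothing of continuous transitions is known for pinning models [16]. It has also been studied for the layered Ising model [11, 26], whose disorder depends on one coordinate only. To our knowledge, finiteness of the specific heat in the setting of Weinrib and Halperin has not been proved for any $a$.

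Our purpose is threefold. First, we bound the influence of boundary conditions and the averaged energy correlations, uniformly through the critical point. Second, we deduce that the specific heat is finite and continuous for all $0<a<2$. This is Theorem 3, the main result. Third, we show that, in the parameter which shifts the underlying Gaussian field, the free energy is of class $C^\gamma$ for all $\gamma<1+2/a$. The predicted optimal value is $4/a$, and we do not reach it.

The mechanism is as follows. Shifting the field by $s$ in a box of size $L$ costs an entropy of order $s^2L^a$. Hence averages of local quantities are smooth on the scale $s\approx L^{-a/2}$, and their derivatives are Hermite coefficients. To use this, one must bound the interaction free energy across an annulus of size $L$. The trivial bound $O(L)$ suffices only for $a<1$. We prove the bound $L^{1-a/2+\varepsilon}$, which suffices for all $a<2$.

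Sections 2–4 collect the required facts on the Ising model, the random couplings and Gaussian shifts. Crossing estimates are stated in Section 5 and proved in Section 6. The results on the specific heat are stated in Section 7 and proved in Section 8. Open questions are listed in Section 9.

The symbols $\mathbf P$ and $\mathbf E$ refer to the disorder. The letters $c$ and $C$ stand for positive constants which may change from line to line and never depend on the size of a box.

## 2. The Ising model and its random-cluster representation

This section recalls standard material, for which we refer to [15, 19].

A *network* $H$ is a finite multigraph with couplings $J_e\ge0$. For $\sigma\in\{-1,1\}^{V(H)}$ put $\sigma_A:=\prod_{x\in A}\sigma_x$, and $\sigma_e:=\sigma_x\sigma_y$ if $e=xy$. Let
$$Z_H:=\sum_\sigma\exp\Big(\sum_eJ_e\sigma_e\Big).$$
The corresponding expectation and covariance are denoted by $\langle\cdot\rangle_H$ and $\langle\cdot\,;\cdot\rangle_H$.

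By the Griffiths inequalities, $\langle\sigma_A\rangle_H\ge0$ and $\langle\sigma_A;\sigma_B\rangle_H\ge0$. Hence correlations increase when couplings are raised or vertices are identified, and
$$d_H(x,y):=-\log\langle\sigma_x\sigma_y\rangle_H$$
satisfies the triangle inequality. Distances between sets are defined by taking minima.

The magnetization is concave in nonnegative external fields [18]. Let $u,v$ be distinct non-adjacent vertices. Regarding the couplings at $u$, and then those at $v$, as external fields gives
$$\langle\sigma_u\sigma_v\rangle_H\le\sum_{e=ux}\ \sum_{f=yv}J_eJ_f\,\langle\sigma_x\sigma_y\rangle_{H\setminus\{u,v\}},\tag{1}$$
where loops are omitted from the sums.

Let $\Lambda_L$ be the subgraph of $\mathbb Z^2$ on $[-L,L]^2$, and write $\langle\cdot\rangle_L:=\langle\cdot\rangle_{\Lambda_L}$. A superscript $+$ means that all boundary vertices are identified. Let $e_0$ be the edge from $(0,0)$ to $(1,0)$.

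**Definition 1.** The boundary influence on the energy is
$$m_L:=\langle\sigma_{e_0}\rangle_L^+-\langle\sigma_{e_0}\rangle_L\in[0,1].$$

As a box grows, the free expectation of $\sigma_e$ increases and the $+$ expectation decreases. In particular, $m_L$ is non-increasing, and $0\le\langle\sigma_{e_0}\rangle_n-\langle\sigma_{e_0}\rangle_L\le m_L$ for $n\ge L$.

*Remark 1.* If one coupling varies within a compact subinterval of $(0,\infty)$, then $\langle\sigma_A;\sigma_B\rangle_H$ and $m_L$ change by at most a constant factor, which depends only on the interval. Indeed, Ginibre's change of variables [17] gives
$$Z_H^2\langle\sigma_A;\sigma_B\rangle_H=\sum_{\varsigma}(1-\varsigma_B)\sum_\sigma\sigma_A\sigma_B\prod_{e:\,\varsigma_e=1}(\cosh2J_e+\sigma_e\sinh2J_e),$$
where $\varsigma$ is a second spin configuration. As a function of $J_e$, this is a nonnegative combination of $1$, $\cosh 2J_e$ and $\sinh 2J_e$. The same argument applies to $Z_{\Lambda_L}^+Z_{\Lambda_L}m_L$, with $\sigma$ constant on the boundary and with $(1-\varsigma_{e_0})\sigma_{e_0}$ in place of $(1-\varsigma_B)\sigma_A\sigma_B$.

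The random-cluster measure on $\omega\in\{0,1\}^{E(H)}$ is
$$\phi_H(\omega):=Z_H^{-1}e^{\sum_eJ_e}\,2^{k(\omega)}\prod_ep_e^{\omega_e}(1-p_e)^{1-\omega_e},\qquad p_e:=1-e^{-2J_e},$$
where $k(\omega)$ is the number of open clusters. It satisfies $\phi_H(x\leftrightarrow y)=\langle\sigma_x\sigma_y\rangle_H$ and, for $e\ne f$,
$$\phi_H(\omega_e)=\tfrac12p_e(1+\langle\sigma_e\rangle_H),\qquad\operatorname{Cov}_{\phi_H}(\omega_e,\omega_f)=\tfrac14p_ep_f\langle\sigma_e;\sigma_f\rangle_H.\tag{2}$$
It is positively associated and stochastically increasing in the couplings. Therefore, if $B_i$ are increasing events on subnetworks $H_i\subset H$ and $\bigcap_iB_i\subset B$, then
$$-\log\phi_H(B)\le-\sum_i\log\phi_{H_i}(B_i).\tag{3}$$

The dual couplings are defined by $\tanh J_e^*=e^{-2J_e}$. A dual edge is open when the edge which it crosses is closed. Under $\phi_{\Lambda_L}^+$, the dual edges joining the inner faces of $\Lambda_L$ follow the random-cluster measure with the couplings $J^*$.

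## 3. Strongly dependent random couplings

We identify the edges of $\mathbb Z^2$ with their midpoints. These form a translate of the lattice generated by $(1/2,\pm1/2)$, whose frequency domain is $\mathbb T:=\{\lambda\in\mathbb R^2:|\lambda_1|+|\lambda_2|\le2\pi\}$.

**Assumption 1.** The field $\eta=(\eta_e)$ is a stationary Gaussian field on the lattice of midpoints, with zero mean and unit variance. Its law is invariant under all symmetries of $\mathbb Z^2$. For some $a\in(0,2)$,
$$\mathbf E\,\eta_e\eta_f=\int_{\mathbb T}e^{i\lambda\cdot(e-f)}\rho(\lambda)\,d\lambda,\qquad c|\lambda|^{a-2}\le\rho(\lambda)\le C|\lambda|^{a-2}.$$

**Assumption 2.** The couplings are $J_e=\beta G(\eta_e+t)$, where $\beta>0$ and $t\in\mathbb R$. The function $G$ is non-decreasing, non-constant, and bounded away from $0$ and $\infty$.

*Example 1.* The Cauchy covariance $(1+|e-f|^2)^{-a/2}$ satisfies Assumption 1. It is a mixture of Gaussian kernels, and its spectral density on $\mathbb R^2$ is a multiple of
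$$\int_0^\infty s^{a/2-2}e^{-s-|\lambda|^2/(4s)}\,ds.$$
This function is positive, has order $|\lambda|^{a-2}$ at the origin, and decays exponentially. The density $\rho$ is its periodization.

*Example 2.* Let $G(x)=G_1$ for $x\le0$ and $G(x)=G_2$ for $x>0$, where $0<G_1<G_2$. Then the strong bonds form an excursion set of $\eta$, and $t$ determines their density. Two-valued couplings of this kind are used in simulations, see [9].

**Definition 2.** The quenched free energy is
$$F(\beta,t):=\lim_{n\to\infty}(2n+1)^{-2}\,\mathbf E\log Z_{\Lambda_n}.$$
The specific heat is $\beta^2\partial_\beta^2F$.

The limit exists by the usual subadditivity argument. Comparison with constant couplings shows that the model has a phase transition at some $\beta\in(0,\infty)$.

From now on, $(\beta,t)$ ranges over a fixed compact set and $j(x):=\beta G(x+t)$. There is a constant $A$ such that
$$j\text{ is non-decreasing},\qquad A^{-1}\le j\le A,\qquad j(A)-j(-A)\ge A^{-1}.\tag{4}$$
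The constants in Theorems 1 and 2 depend on $j$ only through $A$.

Since $\rho$ is bounded below, we can write
$$\eta=\zeta+\xi,\tag{5}$$
where $\zeta$ and $\xi$ are independent centred Gaussian fields and the $\xi_e$ are independent with a common positive variance. Let $(b_e)$ be supported on $N$ edges. Splitting the spectral integral at $|\lambda|=N^{-1/2}$ gives
$$\mathbf{Var}\sum_eb_e\zeta_e\le\mathbf{Var}\sum_eb_e\eta_e\le CN^{-a/2}\Big(\sum_e|b_e|\Big)^2+CN^{1-a/2}\sum_eb_e^2\le CN^{1-a/2}\sum_eb_e^2.\tag{6}$$

## 4. Gaussian shifts and Hermite polynomials

The facts on Gaussian spaces used here can be found in [21].

Let $h=(h_e)$ be finitely supported, with Fourier transform $\hat h$. Since $1/\rho$ is bounded, the closed linear span of $\eta$ contains a variable $W(h)$ with
$$\mathbf E\,W(h)\eta_e=h_e,\qquad\|h\|^2:=\mathbf E\,W(h)^2=|\mathbb T|^{-2}\int_{\mathbb T}\frac{|\hat h(\lambda)|^2}{\rho(\lambda)}\,d\lambda.$$
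These variables are dense in the span, because trigonometric polynomials are dense in $\mathbf L_2(\mathbb T,d\lambda/\rho)$.

We call $h$ a *cut-off at scale $L$* if $0\le h\le1$, $h$ is $C/L$-Lipschitz, and $h$ vanishes outside $\Lambda_{5L}$. For such $h$, Parseval's identity gives $\int|\hat h|^2\le CL^2$ and $\int|\lambda|^2|\hat h|^2\le C$. As $|\lambda|^{2-a}\le L^{a-2}+L^a|\lambda|^2$, we obtain
$$\|h\|\le CL^{a/2}.\tag{7}$$

Let $Y$ be a Borel function of finitely many $\eta_e$ with $|Y|\le M$. The Cameron–Martin formula reads
$$\mathbf E\,Y(\eta+h)=\mathbf E\big[Y\exp(W(h)-\|h\|^2/2)\big].$$
The exponential is the generating function of the multivariate Hermite polynomials, or Wick products. Thus
$$\partial_{h_1}\cdots\partial_{h_k}\mathbf EY:=\frac{\partial^k}{\partial s_1\cdots\partial s_k}\mathbf E\,Y\Big(\eta+\sum_is_ih_i\Big)\Big|_{s=0}=\mathbf E\big[Y\,{:}W(h_1)\cdots W(h_k){:}\big].$$
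The Wick product has $\mathbf L_q$-norm at most $C_{k,q}\prod_i\|h_i\|$ for every finite $q$. By Hölder's inequality, for $\varepsilon\in(0,1)$,
$$|\partial_{h_1}\cdots\partial_{h_k}\mathbf EY|\le C_{k,\varepsilon}\,M^\varepsilon(\mathbf E|Y|)^{1-\varepsilon}\prod_{i=1}^k\|h_i\|.\tag{8}$$

## 5. Crossing estimates for strongly dependent couplings

We begin with a deterministic inequality. It bounds the Euclidean norm of the gradient of a boundary correlation with respect to the couplings, independently of the size of the network.

**Lemma 1.** *Let $u,v$ be distinct non-adjacent vertices of a network which remains planar when the edge $uv$ is added. Put $P:=\langle\sigma_u\sigma_v\rangle$. Then*
$$\sum_e\sinh(2J_e)\,\langle\sigma_u\sigma_v;\sigma_e\rangle^2\le2P(1-P^2).$$

*Remark 2.* The proof computes the area of an s-embedding. These embeddings were introduced by Chelkak [8], building on the order–disorder correlators of [22] and on Smirnov's primitive of a squared observable [30]. The use of random currents for planar identities such as (11) follows [2]. All the properties which we need are verified below.

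Let $R_\ell$ be the subgraph of $\mathbb Z^2$ on $[0,2\ell]\times[0,\ell]$.

**Definition 3.** The crossing cost at scale $\ell$ is
$$\tau_\ell:=-\log\phi_{\Lambda_{4\ell}}(\text{an open path in }R_\ell\text{ joins its left and right sides}).$$
The same quantity for the dual lattice with the couplings $J^*$ is denoted by $\tau_\ell^*$. We put $Q_\ell:=\mathbf E\tau_\ell$ and $Q_\ell^*:=\mathbf E\tau_\ell^*$.

Opening a straight path shows that $\tau_\ell,\tau^*_\ell\le C\ell$.

Let $R_\ell^*$ be the network, with couplings $J^*$, of the dual edges which cross the edges of $R_\ell$ not lying on its left or right side. It has a bottom row and a top row, at heights $-1/2$ and $\ell+1/2$. Each row consists of $2\ell$ vertices of degree one. An *$r$-window* is a set of at most $r$ consecutive vertices in one of these rows. Put
$$\theta:=1-a/2.$$

The next lemma shows that an expensive crossing forces a cheap dual crossing with approximately prescribed ends.

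**Lemma 2.** *Let $\delta\in(0,1/2)$ and $r:=\lfloor\ell^{1-\delta}\rfloor$. If $\ell$ is sufficiently large and $Q_\ell\ge\ell^{\theta+2\delta}$, then there are non-random $r$-windows $b$ and $b'$, in the bottom and the top row respectively, such that*
$$\mathbf E\,d_{R_\ell^*}(b,b')\le\ell^{\theta+2\delta}.$$

**Theorem 1.** *Under Assumptions 1 and 2, for every $\varepsilon>0$,*
$$\min(Q_L,Q_L^*)\le C_\varepsilon L^{1-a/2+\varepsilon},\qquad L\ge1.$$

*Remark 3.* The proof of Lemma 2 uses only that $j$ is a Borel function with values in a compact subinterval of $(0,\infty)$. The dual couplings have the same form. The dual lattice has the same edge midpoints and the same symmetries as $\mathbb Z^2$. Hence Lemma 2 also holds with the two lattices interchanged.

## 6. Proofs of the results of Section 5

**Proof of Lemma 1.** Loops contribute nothing. Parallel edges can be merged, since they have the same covariance and $\sinh$ is superadditive. After adding vertices and edges with zero couplings, we may assume that the network is a simple triangulation of the sphere which contains the edge $g=uv$, with $J_g=0$. Since the graph is simple, its dual stays connected when any two edges are deleted.

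Label the endpoints $x,y$ and the adjacent faces $p,q$ of each edge so that $x$ is on the left when the edge is crossed from $p$ to $q$. For $g$, the labels are $(x,y,p,q)=(u,v,o',o)$.

Let $\gamma$ be a dual walk which starts at $o$ and does not cross $g$. Let $\mu_\gamma$ be the product of $e^{-2J_e\sigma_e}$ over the edges which $\gamma$ crosses an odd number of times, and put
$$z(x,\gamma):=\langle(\sigma_u+i\sigma_v)\sigma_x\mu_\gamma\rangle.$$
Two such walks ending at the same face $p$ differ, modulo 2, by the edge boundary of a vertex set which contains both or neither of $u,v$. Reversing the spins in this set shows that the two values of $z$ agree up to sign. Thus $z(x,p)^2:=z(x,\gamma)^2$ is well defined.

Fix $e=xy\ne g$ and a walk $\gamma$ from $o$ to $p$ which crosses neither $e$ nor $g$. Write
$$z_1:=z(x,\gamma),\qquad z_2:=z(y,\gamma),\qquad\mathsf c:=\cosh2J_e,\qquad\mathsf s:=\sinh2J_e.$$
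Extending $\gamma$ across $e$ multiplies $\mu_\gamma$ by $\mathsf c-\mathsf s\sigma_x\sigma_y$. Hence
$$z(x,q)^2=(\mathsf cz_1-\mathsf sz_2)^2,\qquad z(y,q)^2=(\mathsf cz_2-\mathsf sz_1)^2,$$
and therefore
$$z(x,q)^2-z(y,q)^2=z(x,p)^2-z(y,p)^2.\tag{9}$$

Consider the graph which joins every face to its three vertices. Its cycles are generated by the quadrilaterals $xpyq$ with $xy\neq g$. By (9), there is a complex function $S$ on the vertices and faces such that $S(x)-S(p)=z(x,p)^2$ for all incident pairs. Put
$$\mathcal A_e:=\operatorname{Im}\Big[\overline{(S(x)-S(y))}\,(S(q)-S(p))\Big].$$
The increments of $S$ over the faces around any vertex sum to zero. Collecting the terms containing each $\overline{S(x)}$ therefore gives $\sum_e\mathcal A_e=0$, where the sum includes $g$.

The empty walk gives $z(u,o)^2=(1+iP)^2$ and $z(v,o)^2=(P+i)^2$. The walk around $u$ gives $z(u,o')^2=(1-iP)^2$. Thus $S(u)-S(v)=2(1-P^2)$ and $S(o)-S(o')=-4iP$, so that
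$$\sum_{e\ne g}\mathcal A_e=-\mathcal A_g=8P(1-P^2).\tag{10}$$

We claim that, for $e\ne g$,
$$\operatorname{Im}(\bar z_1z_2)=\kappa_e:=\langle\sigma_u\sigma_v;\sigma_e\rangle.\tag{11}$$
The left-hand side equals
$$\langle\sigma_u\sigma_x\mu_\gamma\rangle\langle\sigma_v\sigma_y\mu_\gamma\rangle-\langle\sigma_u\sigma_y\mu_\gamma\rangle\langle\sigma_v\sigma_x\mu_\gamma\rangle.$$
Expand the exponentials in each factor in power series, and collect the terms according to the total multiplicities $\mathbf n=(\mathbf n_f)$ of the edges. Only multigraphs $\mathbf n$ with the set of odd vertices $\{u\}\triangle\{v\}\triangle\{x\}\triangle\{y\}$ contribute. The number of subgraphs of $\mathbf n$ with odd vertices $\{u\}\triangle\{x\}$ equals the number of its even subgraphs if $u\leftrightarrow x$ in $\mathbf n$, and is zero otherwise. Expanding $\kappa_e$ in the same way, we get, with common weights $\pi(\mathbf n)\ge0$,
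$$\operatorname{Im}(\bar z_1z_2)=\sum_{\mathbf n}\pi(\mathbf n)(-1)^{\mathbf n(\gamma)}\big(\mathbf 1_{u\leftrightarrow x}-\mathbf 1_{u\leftrightarrow y}\big),\qquad\kappa_e=\sum_{\mathbf n}\pi(\mathbf n)\,\mathbf 1_{u\not\leftrightarrow v}.$$
Here $\mathbf n(\gamma)$ is the total multiplicity crossed by $\gamma$.

If $u\leftrightarrow v$, then $x\leftrightarrow y$ by parity, and both summands vanish. Otherwise, $u$ is connected to exactly one of $x,y$, and $v$ to the other. The two clusters are then separated by a simple dual cycle which crosses only edges of multiplicity zero. This cycle crosses both $g$ and $e$. Orient it with $u$ on the left, and let $\gamma'$ be its arc from $o$ to $p$. This arc avoids $g$, and $\mathbf n(\gamma')=0$.

Modulo 2, the walks $\gamma$ and $\gamma'$ together bound a vertex set which does not separate $u$ from $v$. The number of odd vertices in this set has the parity of $\mathbf n(\gamma)$. If $u\leftrightarrow x$, the cycle crosses $e$ from $p$ to $q$. Then $\gamma'$ avoids $e$, the set does not separate $x$ from $y$, and $\mathbf n(\gamma)$ is even. If $u\leftrightarrow y$, then $\gamma'$ crosses $e$ once, and $\mathbf n(\gamma)$ is odd. In both cases the summands agree, which proves (11).

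Finally,
$$S(x)-S(y)=z_1^2-z_2^2,\qquad S(q)-S(p)=\mathsf s\big(2\mathsf cz_1z_2-\mathsf s(z_1^2+z_2^2)\big).$$
Write $\bar z_1z_2=\varrho+i\kappa_e$. Since $\kappa_e\ge0$ and $\mathsf c^2=1+\mathsf s^2$, the Cauchy–Schwarz inequality gives
$$\mathcal A_e=2\mathsf s\kappa_e\big[\mathsf c(|z_1|^2+|z_2|^2)-2\mathsf s\varrho\big]\ge4\mathsf s\kappa_e\Big[\mathsf c\sqrt{\kappa_e^2+\varrho^2}-\mathsf s\varrho\Big]\ge4\mathsf s\kappa_e^2.$$
Together with (10), this proves the lemma. $\square$

**Proof of Lemma 2.** We use two results on finitely many independent real variables.

The first is Theorem 13 in [25]. Let $\Xi\ge0$ be a function of these variables, and let $\Xi_e$ be its infimum over the variable with index $e$. Suppose that $\Xi-\Xi_e\le1$ and $\sum_e(\Xi-\Xi_e)^2\le K\Xi$, where $K\ge1$. Then, with $\mu:=\mathbf E\Xi$ and $s>0$,
$$\mathbf P(\Xi>\mu+s)\le e^{-s^2/(2K\mu+Ks)},\qquad\mathbf P(\Xi<\mu-s)\le e^{-s^2/(2K\mu)}.\tag{12}$$

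The second is the van den Berg–Kesten–Reimer inequality, in the form proved in [5]. A Borel event $V$ *occurs $m$ times disjointly* if there are $m$ disjoint sets of variables, the values on each of which force $V$. The probability of this is at most $\mathbf P(V)^m$.

We combine these results to obtain an exponent which is the product of the sizes of two transversal families. A similar product appears in the count of spanning clusters in [1]. Write $R:=R_\ell$, $R^*:=R_\ell^*$, $d^*:=d_{R^*}$ and $w:=5\log\ell$.

*Step 1: walls.* Fix windows $b,b'$. Let $\Gamma,\Gamma'$ be vertex-disjoint simple paths in $R^*$ from $b$ to $b'$, with $\Gamma$ to the left of $\Gamma'$. Identify the vertices of $R$ to the left of $\Gamma$ into a vertex $u$, identify those to the right of $\Gamma'$ into a vertex $v$, and discard the loops. We call the resulting network $D$ a *wall* and put $P_D:=\langle\sigma_u\sigma_v\rangle_D$. The vertices $u,v$ are non-adjacent and lie on the outer face, so Lemma 1 applies. Define
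$$\Xi=\Xi^{b,b'}:=\max_{\mathcal D}\sum_{D\in\mathcal D}\big(\tfrac12-P_D\big)_+^2,$$
where $\mathcal D$ runs over the families of edge-disjoint walls. We regard $\Xi$ as a function of the couplings of $R$, each ranging over $[A^{-1},A]$.

Let $\mathcal D$ be an optimal family. If $e$ belongs to none of its walls, then $\Xi_e=\Xi$. Suppose that $e\in D\in\mathcal D$. As $\partial P_D/\partial J_e=\langle\sigma_u\sigma_v;\sigma_e\rangle_D$, Remark 1 shows that any change of $J_e$ changes $P_D$ by at most $C\langle\sigma_u\sigma_v;\sigma_e\rangle_D$. Hence $\Xi-\Xi_e\le1/4$ and
$$\Xi-\Xi_e\le C\big(\tfrac12-P_D\big)_+\langle\sigma_u\sigma_v;\sigma_e\rangle_D.$$
By Lemma 1, $\sum_e(\Xi-\Xi_e)^2\le K\Xi$ for a constant $K$. Given the field $\zeta$ from (5), the couplings are independent. Thus (12) holds conditionally on $\zeta$.

*Step 2: many walls exist with polynomial probability.* Partition each row of $R^*$ into at most $3\ell/r$ windows, and put
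$$n:=\Big\lfloor\frac{Q_\ell r^2}{36w\ell^2}\Big\rfloor\ge\frac{c\,\ell^\theta}{\log\ell}.$$
Let $\chi(x)$ be the $d_R$-distance from the left side of $R$ to $x$. Then $\chi\ge\tau_\ell$ on the right side, and
$$\langle\sigma_x\sigma_y\rangle_R\le e^{-|\chi(x)-\chi(y)|}.\tag{13}$$
In particular, $\chi$ changes by at most $C$ along an edge.

Suppose that $\tau_\ell\ge Q_\ell/2$. For each integer $k\ge0$ with $kw<Q_\ell/2$, the edge boundary of $\{\chi\le kw\}$ separates the left side from the right side. Its dual therefore contains a simple path from the bottom row to the top row. Both endpoints of each edge crossed by this path satisfy $|\chi-kw|\le C$. So, for large $\ell$, the paths for different $k$ are vertex-disjoint.

At least $2n$ of these paths start in a common window and end in a common window. Order them from left to right and pair them consecutively. This gives $n$ edge-disjoint walls. The two paths of each wall correspond to different values of $k$. By (1), (13) and the Griffiths inequalities,
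$$P_D\le C\ell^4e^{-w}\le\tfrac14.$$
Hence $\Xi^{b,b'}\ge n/16$ for this pair of windows.

Since $\tau_\ell\le C\ell$, we have $\mathbf P(\tau_\ell\ge Q_\ell/2)\ge c/\ell$. There are at most $C\ell^{2\delta}\le C\ell$ pairs of windows. We can therefore fix a non-random pair $b,b'$ such that
$$\mathbf P(\Xi\ge n/16)\ge2\ell^{-3}.\tag{14}$$

*Step 3: transversal layers.* Identify the vertices of $b$ in $R^*$, and also those of $b'$. Let $P^*$ be the correlation of the two resulting spins, and put $V:=\{P^*\le1/4\}$.

For a wall $D$, consider the dual edges of $D$, with their bottom-row vertices identified and their top-row vertices identified. These vertices lie in $b$ and $b'$ respectively. By Kramers–Wannier duality, the correlation of the two resulting spins is the ratio of the probabilities of $\{\sigma_u\neq\sigma_v\}$ and $\{\sigma_u=\sigma_v\}$ in $D$. The Griffiths inequalities then give
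$$\frac{1-P_D}{1+P_D}\le P^*.$$
On $V$, every wall thus has $P_D\ge3/5$. Consequently,
$$V\subset\{\Xi=0\}.\tag{15}$$

We claim that on the event $B_m:=\{d^*(b,b')\ge2mw\}$ the event $V$ occurs $m$ times disjointly. Put $\chi^*(x):=d^*(b,x)$. For $k=0,2,\dots,2m-2$, let $E_k$ be the set of edges of $R^*$ with an endpoint in $\{kw<\chi^*<(k+1)w\}$. These sets are disjoint, because $\chi^*$ changes by at most $C<w$ along an edge.

Identify the set $\{\chi^*\le kw\}\supset b$ into one vertex and the set $\{\chi^*\ge(k+1)w\}\supset b'$ into another. The correlation of these two vertices depends only on the couplings in $E_k$. It bounds $P^*$ from above, whatever the other couplings are. By (1) and the analogue of (13) for $\chi^*$, it is at most $C\ell^4e^{-w}\le1/4$. Thus the couplings in each $E_k$ force $V$, as claimed.

*Step 4: concentration.* Restrict $\zeta$ to the edges of $R$, and let
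$$\mathcal G:=\{z:\mathbf P(\Xi\ge n/16\mid\zeta=z)\ge\ell^{-3}\}.$$
By (14), $\mathbf P(\zeta\in\mathcal G)\ge\ell^{-3}$.

Let $z'\in\mathcal G$. As $n/\log\ell\to\infty$, the first bound in (12) forces $\mathbf E(\Xi\mid\zeta=z')\ge n/32$. The second bound and (15) then give $\mathbf P(V\mid\zeta=z')\le e^{-cn}$. By Step 3,
$$\mathbf P(B_m\mid\zeta=z')\le e^{-cnm}.$$
Passing from $z'$ to another value $z$ amounts to a shift of $\xi$. The Cameron–Martin formula for $\xi$ and the Cauchy–Schwarz inequality yield
$$\mathbf P(B_m\mid\zeta=z)\le\exp\big(-cnm/2+C|z-z'|^2\big),\tag{16}$$
where $|\cdot|$ is the Euclidean norm.

By (6), the covariance matrix of $\zeta$ has norm at most $C\ell^{2\theta}$. By Gaussian concentration [23], with probability at least $1-\ell^{-3}$ the vector $\zeta$ lies within distance $C\ell^\theta\sqrt{\log\ell}$ of $\mathcal G$. Choose
$$m:=\lceil C_1\ell^{2\theta}\log\ell/n\rceil\le C\ell^\theta\log^2\ell,$$
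with $C_1$ sufficiently large. Then (16) gives $\mathbf P(B_m)\le2\ell^{-3}$. Since $d^*(b,b')\le C\ell$ always,
$$\mathbf E\,d^*(b,b')\le2mw+1\le C\ell^\theta\log^3\ell\le\ell^{\theta+2\delta}$$
for large $\ell$. $\square$

**Proof of Theorem 1.** A *brick of size $\ell$* is the image, under a lattice symmetry, of $R_\ell$ together with its crossing event and its box $\Lambda_{4\ell}$. We use the standard gluing construction. A rectangle with both sides between $2\ell$ and $20\ell$ is crossed in a given direction whenever certain bricks of size $\ell$ inside it, at most $C$ in number, are crossed. One takes overlapping bricks along that direction and one transversal brick in each overlap. Crossings of four such rectangles produce a circuit in a square annulus.

Fix $\delta\in(0,1/2)$. For large $L$, put $\ell:=\lfloor L/4\rfloor$ and $r:=\lfloor\ell^{1-\delta}\rfloor$. The boxes of all bricks of size $\ell$ in $R_L$ lie in $\Lambda_{4L}$. By (3) and the invariance of $\eta$,
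$$Q_L\le CQ_\ell,\qquad Q_L^*\le CQ_\ell^*.\tag{17}$$

Suppose that $Q_\ell\ge\ell^{\theta+2\delta}$, and let $b,b'$ be the windows from Lemma 2. Stack eight copies of $R_\ell^*$, each being the reflection of the previous one in their common row. Consecutive copies share a window. In each copy, require an open dual path between its two windows. The expected cost of this event is at most $\ell^{\theta+2\delta}$, because
$$-\log\phi_{R^*_\ell}(b\leftrightarrow b')\le d_{R_\ell^*}(b,b').$$
Around a vertex of each shared window, require an open dual circuit in the square annulus with radii $r$ and $3r$. By gluing bricks of size $r$, this has expected cost at most $CQ_r^*$.

Each circuit meets both paths which end in its window. The union of the paths and circuits is therefore connected. Its height is at least $8(\ell+1)>2L$, and its width is at most $2\ell+6r\le L$. So it crosses a dual brick of size $L$, whose box contains all the networks used. By (3),
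$$Q_L^*\le C\ell^{\theta+2\delta}+CQ_r^*.\tag{18}$$
By Remark 3, if $Q_\ell^*\ge\ell^{\theta+2\delta}$, then (18) holds without the stars.

Put $M_L:=\min(Q_L,Q_L^*)$. If $M_\ell<\ell^{\theta+2\delta}$, we apply (17). Otherwise, we apply both versions of (18). In either case,
$$M_L\le CL^{\theta+2\delta}+CM_r.$$
Since $Cr^{\theta+2\delta}\le\frac12L^{\theta+2\delta}$ for large $L$, induction gives $M_L\le C_\delta L^{\theta+2\delta}$. $\square$

## 7. Energy correlations and the specific heat

Assumptions 1 and 2 are in force throughout this section. All bounds are uniform for $(\beta,t)$ in compact subsets of $(0,\infty)\times\mathbb R$, including those which meet the critical line.

A derivative along a shift of $\eta$ contains the weights $j'(\eta_f)$, which may vanish with high probability. The following lemma removes them.

**Lemma 3.** *Let $j$ be continuously differentiable and satisfy (4). Let $Y$ be $m_L$ or $\langle\sigma_{e_0};\sigma_f\rangle_n$. Then, for $\varepsilon\in(0,1)$ and every edge $f$,*
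$$\mathbf EY\le C_\varepsilon\big(\mathbf E[j'(\eta_f)Y]\big)^{1-\varepsilon}.$$

**Theorem 2.** *For every $\varepsilon>0$ and all $n,L\ge1$,*
$$\mathbf E\,m_L\le C_\varepsilon L^{-1+\varepsilon},\tag{19}$$
$$\sum_{f\in E(\Lambda_n)\setminus E(\Lambda_L)}\mathbf E\langle\sigma_{e_0};\sigma_f\rangle_n\le C_\varepsilon L^{a/2-1+\varepsilon}.\tag{20}$$

*Remark 4.* In the pure critical model, the energy correlation has order $|f|^{-2}$. Every dyadic scale then contributes a constant to the specific heat, which produces Onsager's logarithm. By (20), these contributions decrease geometrically under strongly dependent disorder.

**Theorem 3.** *Let $0<a<2$. For every $t$, the function $\beta\mapsto F(\beta,t)$ is twice continuously differentiable on $(0,\infty)$, and its second derivative is locally Hölder continuous. In particular, the specific heat is finite and continuous at the critical temperature.*

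In the parameter $t$ we obtain more regularity, and it increases without bound as $a\to0$.

**Theorem 4.** *Let $0<a<2$. For every $\beta>0$, the function $t\mapsto F(\beta,t)$ is locally of Hölder class $C^\gamma$ for all $\gamma<1+2/a$.*

*Remark 5.* Suppose that the singular part of $F$ has the form $|t-t_c|^{2-\alpha}$. Then Theorem 4 gives $\alpha\le1-2/a<0$, while the predicted value is $2-4/a$. Neither Theorem 3 nor Theorem 4 requires weak disorder, self-duality, or knowledge of the critical point.

## 8. Proofs of the results of Section 7

**Proof of Lemma 3.** Put $\delta:=\varepsilon/32$. By the density of the variables $W(h)$, there is a finitely supported $h$ with $\|h\|=1$ and $h_f=\mathbf E\,W(h)\eta_f\ge1-\delta$. By stationarity, the size of its support can be chosen independently of $f$.

The field $\eta^\circ:=\eta-W(h)h$ is independent of $W(h)$, and $\mathbf{Var}\,\eta_f^\circ=1-h_f^2\le2\delta$. It coincides with $\eta$ outside the support of $h$. By Remark 1, the variable $Y^\circ:=Y(\eta^\circ)$ satisfies $c_\varepsilon Y^\circ\le Y\le C_\varepsilon Y^\circ$.

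Given $\eta^\circ$, the variable $\eta_f$ is normal with mean $\eta_f^\circ$ and standard deviation $h_f\in[1/2,1]$. Bounding its density from below on $[-A,A]$ and using (4), we get
$$\mathbf E[j'(\eta_f)\mid\eta^\circ]\ge c\,\psi,\qquad\psi:=\exp\big(-4(\eta_f^\circ)^2\big).$$
Thus $\mathbf E[\psi Y^\circ]\le C_\varepsilon\mathbf E[j'(\eta_f)Y]$. As $0\le Y^\circ\le1$, Hölder's inequality gives
$$\mathbf EY^\circ\le\big(\mathbf E[\psi Y^\circ]\big)^{1-\varepsilon}\big(\mathbf E\,\psi^{-1/\varepsilon}\big)^{\varepsilon}.$$
The last factor is bounded by the choice of $\delta$. $\square$

**Proof of Theorem 2.** We may assume that $j$ is smooth with bounded derivative. Indeed, mollifications of $j$ satisfy (4) with $A+1$ in place of $A$ and converge to $j$ almost everywhere. The expectations in (19) and (20) then converge by dominated convergence.

Let $\Lambda:=\Lambda_{16L}$ and $T(J):=\log(Z_\Lambda^+/Z_\Lambda)$. Comparing such a difference of free energies with its derivative is the method of [3, 4]. We have
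$$\frac{\partial T}{\partial J_e}=\langle\sigma_e\rangle_\Lambda^+-\langle\sigma_e\rangle_\Lambda\ge0.\tag{21}$$
Write $\phi_J$ and $\phi^+_J$ for the two random-cluster measures on $\Lambda$. Let $N(\omega)$ be the number of clusters which meet the boundary of $\Lambda$, counted before the boundary is identified. Then
$$e^{T(J)}=\phi_J(2^{1-N}),\qquad e^{-T(J)}=\phi_J^+(2^{N-1}).$$
Let $J^0$ be obtained from $J$ by setting the couplings of $\Lambda_{2L}$ to zero, and put $Y:=T(J)-T(J^0)\ge0$.

Let $O$ be the event that an open circuit surrounds the origin in $\{8L\le|x|_\infty\le10L\}$. Condition $\phi_{J^0}$ on the innermost such circuit $\Gamma$. The configuration outside $\Gamma$ determines $N$. Its conditional law is the one for the couplings $J^\Gamma$ which are infinite on and inside $\Gamma$ and equal to $J$ elsewhere. By (21), $T(J^\Gamma)\ge T(J)$. Summing over $\Gamma$ gives
$$e^{T(J^0)}\ge\phi_{J^0}(O)\,e^{T(J)}.$$

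Let $O^*$ be the corresponding event for the dual lattice, with the annulus centred at $(1/2,1/2)$. Condition $\phi_J^+$ on the innermost dual circuit $\Gamma$. The exterior again determines $N$. It now has the law for the couplings $J_\Gamma$ which vanish on the edges crossed or enclosed by $\Gamma$ and equal $J$ elsewhere. Since $J_\Gamma\le J^0$,
$$e^{-T(J)}\ge\phi_J^+(O^*)\,e^{-T(J^0)}.$$
Therefore,
$$Y\le\min\big(-\log\phi_{J^0}(O),\,-\log\phi_J^+(O^*)\big).$$
Each of $O$ and $O^*$ is implied by the crossing of at most $C$ bricks of size $L$. Their boxes lie in $\Lambda$ and avoid $\Lambda_{2L}$. By (3) and Theorem 1,
$$0\le Y\le CL,\qquad\mathbf EY\le C\min(Q_L,Q_L^*)\le CL^{1-a/2+\varepsilon}.\tag{22}$$

Let $h$ be a cut-off at scale $L$ which equals 1 on $\Lambda_L$ and vanishes outside $\Lambda_{2L}$. A shift by $h$ does not affect $T(J^0)$. By (7), (8), (21) and (22),
$$\sum_eh_e\,\mathbf E\big[j'(\eta_e)(\langle\sigma_e\rangle_\Lambda^+-\langle\sigma_e\rangle_\Lambda)\big]=\partial_h\mathbf EY\le CL^{1+2\varepsilon}.$$
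All the terms are nonnegative. If $e=x+e_0$ lies in $\Lambda_L$, then $\Lambda\subset x+\Lambda_{17L}$, so the corresponding term is at least $\mathbf E[j'(\eta_{e_0})m_{17L}]$. There are at least $L^2$ such edges, whence
$$\mathbf E[j'(\eta_{e_0})m_{17L}]\le CL^{-1+2\varepsilon}.$$
Since $\varepsilon$ is arbitrary and $m_L$ is non-increasing, Lemma 3 gives (19).

To prove (20), let $n>2L$ and put $Y':=\langle\sigma_{e_0}\rangle_n-\langle\sigma_{e_0}\rangle_L\in[0,m_L]$. Let $\mathcal S$ be the set of edges of $\Lambda_n\cap\Lambda_{4L}$ which are not in $\Lambda_{2L}$. Choose a cut-off $h$ at scale $L$ which equals 1 on $\mathcal S$ and vanishes on $\Lambda_L$. By the Griffiths inequalities, (7), (8) and (19), for every $\varepsilon>0$,
$$\sum_{f\in\mathcal S}\mathbf E\big[j'(\eta_f)\langle\sigma_{e_0};\sigma_f\rangle_n\big]\le\partial_h\mathbf EY'\le C_\varepsilon L^{a/2-1+\varepsilon}.$$
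Lemma 3 and Hölder's inequality for the sum yield
$$\sum_{f\in\mathcal S}\mathbf E\langle\sigma_{e_0};\sigma_f\rangle_n\le C_\varepsilon|\mathcal S|^\varepsilon\big(L^{a/2-1+\varepsilon}\big)^{1-\varepsilon}\le C_\varepsilon L^{a/2-1+4\varepsilon}.$$
The exponent is negative for small $\varepsilon$. Summation over dyadic scales proves (20). $\square$

**Proof of Theorem 3.** Write $G_e:=G(\eta_e+t)$ and
$$u_n(\beta):=2\,\mathbf E\big[G_{e_0}\langle\sigma_{e_0}\rangle_n\big].$$
By (19), the smooth functions $u_n$ increase locally uniformly to a continuous function $u$. If an edge $e$ is at distance at least $k$ from the boundary of $\Lambda_n$, then $2\mathbf E[G_e\langle\sigma_e\rangle_n]$ lies between $u_k$ and $u$, by monotonicity and symmetry. Hence the derivatives of the finite-volume free energies converge boundedly to $u$, and $\partial_\beta F=u$.

Next,
$$u_n'(\beta)=2\sum_{f\in E(\Lambda_n)}\mathbf E\big[G_{e_0}G_f\langle\sigma_{e_0};\sigma_f\rangle_n\big],\qquad|u_n''(\beta)|\le Cn^4.$$
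Let $n'\ge n\ge2$ and $L:=\lfloor n^{1/4}\rfloor$. By (20), the edges outside $\Lambda_L$ contribute at most $CL^{a/2-1+\varepsilon}$ to each of $u_n'$ and $u_{n'}'$.

For an edge $f$ of $\Lambda_L$, put $\Delta_f:=\langle\sigma_f\rangle_{n'}-\langle\sigma_f\rangle_n$. Then $0\le\mathbf E\Delta_f\le\mathbf E\,m_{n-L}\le Cn^{-1+\varepsilon}$. A monotone coupling of $\phi_{\Lambda_n}$ and $\phi_{\Lambda_{n'}}$, together with (2), gives
$$\big|\langle\sigma_{e_0};\sigma_f\rangle_{n'}-\langle\sigma_{e_0};\sigma_f\rangle_n\big|\le C(\Delta_{e_0}+\Delta_f).$$
For $f=e_0$, this follows directly from $\langle\sigma_f;\sigma_f\rangle=1-\langle\sigma_f\rangle^2$. Thus, for small $\varepsilon$,
$$|u_{n'}'-u_n'|\le CL^{a/2-1+\varepsilon}+CL^2n^{-1+\varepsilon}\le Cn^{-\kappa},\qquad\kappa:=\frac{2-a}{10}.$$
Therefore, $u_n'$ converges locally uniformly, and $u$ is continuously differentiable. Moreover, for every $n$,
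$$|u'(\beta_1)-u'(\beta_2)|\le Cn^{-\kappa}+Cn^4|\beta_1-\beta_2|.$$
Optimizing over $n$ shows that $u'=\partial_\beta^2F$ is locally Hölder continuous with exponent $\kappa/(4+\kappa)$. $\square$

**Proof of Theorem 4.** For an edge $e$ of a network $H$, put
$$U_{e,H}:=\log Z_H-\log Z_{H\setminus e}=-\log\big(\cosh J_e-\langle\sigma_e\rangle_H\sinh J_e\big).$$
This is a bounded Lipschitz function of $\langle\sigma_e\rangle_H$. Let $\mathbf 1_e$ be the indicator of $e$. The variable $W(\mathbf 1_e)$ is centred and independent of $(\eta_f)_{f\ne e}$. By the Cameron–Martin formula,
$$\partial_t\,\mathbf E\log Z_{\Lambda_n}=\sum_{e\in E(\Lambda_n)}\mathbf E\big[U_{e,\Lambda_n}W(\mathbf 1_e)\big].\tag{23}$$

Define $v_L(t):=2\,\mathbf E[U_{e_0,\Lambda_L}W(\mathbf 1_{e_0})]$ and $Y_L:=U_{e_0,\Lambda_{2L}}-U_{e_0,\Lambda_L}$. Then
$$v_{2L}-v_L=2\,\partial_{\mathbf 1_{e_0}}\mathbf EY_L,\qquad|Y_L|\le Cm_L.$$
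The variable $Y_L$ depends only on the edges of $\Lambda_{2L}$. Hence differentiation in $t$ coincides with $\partial_h$, where $h$ is a cut-off at scale $L$ equal to 1 on $\Lambda_{2L}$. By (7), (8) and (19),
$$\Big|\frac{d^k}{dt^k}(v_{2L}-v_L)\Big|\le C_{k,\varepsilon}L^{ka/2-1+\varepsilon},\qquad k=0,1,2,\dots$$
Interpolation between consecutive integers shows that, for every $s\ge0$, the $C^s$-norm of $v_{2L}-v_L$ on a compact interval is at most $C_{s,\varepsilon}L^{sa/2-1+\varepsilon}$. Consequently, the smooth functions $v_{2^i}$ converge to a function $v$ in $C^s$ for all $s<2/a$.

The terms in (23) are uniformly bounded. If $e$ is at distance at least $L$ from the boundary of $\Lambda_n$, then, by symmetry, (8) and (19), its term differs from $v_L/2$ by at most $C_\varepsilon L^{-1+\varepsilon}$. Dividing (23) by $(2n+1)^2$ and letting first $n$ and then $L=2^i$ tend to infinity, we obtain $\partial_tF=v$. $\square$

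## 9. Conclusions

Gaussian disorder with correlation exponent $a<2$ removes the divergence of the specific heat of the planar Ising model, however weak the disorder is. This confirms the relevance criterion of Weinrib and Halperin for this model throughout the predicted range. The main ingredient is the crossing estimate of Theorem 1, which needs neither positive correlations of the field nor information on the critical point.

The exact exponents remain undetermined. The following problems are left open:

- to replace $1+2/a$ in Theorem 4 by the predicted value $4/a$, and to prove that $\nu=2/a$;
- to obtain the same regularity in $\beta$ as in $t$;
- to treat functions $G$ of Hermite rank $k\ge2$, for which the criterion suggests relevance when $ka<2$;
- to extend the results to diluted couplings and to Potts models.
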